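\documentclass[11pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\A}{\mathcal A}
\newcommand{\NN}{\mathcal N}
\newcommand{\DD}{\mathcal D}
\newcommand{\TT}{\mathcal T}
\newcommand{\ve}{\varepsilon}
\newcommand{\bt}{\beta}
\newcommand{\om}{\omega}
\newcommand{\vt}{\vartheta}
\newcommand{\pa}{\partial}
\newcommand{\ya}{y^{\mathrm{app}}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\re}{\operatorname{Re}}

\title[Radiative decay of breathers and wobbling kinks]{On the radiative decay of sine-Gordon breathers and wobbling kinks under non-integrable perturbations}
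\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Breathers and wobbling kinks prevent the sine-Gordon (SG) vacuum and kink from being asymptotically stable in the energy space. Formal perturbation theory predicts that, when the nonlinearity is changed by a term of size $\delta$, these solutions slide down their own families by emitting radiation, on the time scale $\delta^{-2}$. We prove this prediction on a time interval of length $\tau_0\delta^{-2}$, for breathers and wobbling kinks of any nonresonant amplitude, and for all symmetric data at distance $c_0\delta^{1/2}$ from them in the energy space. The amplitude follows an explicit ordinary differential equation given by a Fermi golden rule, and the radiated energy does not tend to zero with $\delta$. For the double sine-Gordon equation we show that the decay rate is positive, so that these solutions are orbitally unstable, with exit time exactly of order $\delta^{-2}$. The proof combines B\"acklund transformations, local smoothing in the presence of a threshold resonance, and nonlinear geometric optics with a phase computed from the past of the solution.
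\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Main results}

Let $\phi=\phi(t,x)$, $(t,x)\in\R^2$, be a real solution of the perturbed sine-Gordon equation
\begin{equation}\label{eq}
\phi_{tt}-\phi_{xx}+\sin\phi=\delta g(\phi),\qquad 0<\delta\ll1 .
\end{equation}
Throughout, $g$ is smooth, odd and $2\pi$-periodic, with $g'(0)=0$. The last condition can be arranged by rescaling $t$, $x$ and $\delta$. The main example is the \emph{double sine-Gordon equation},
\begin{equation}\label{dsg}
g(\phi)=\pm(\sin2\phi-2\sin\phi).
\end{equation}
We write $\vec\phi=(\phi,\phi_t)$ and
\[
E[\vec\phi]=\int_\R\Big(\frac12\phi_t^2+\frac12\phi_x^2+1-\cos\phi\Big)dx,\qquad G(\phi)=\int_0^\phi g .
\]
Finite energy solutions are global, and $E[\vec\phi]-\delta\int G(\phi)$ is conserved.

For $\delta=0$ one has the integrable SG equation, with its kink $Q(x)=4\arctan e^x$. It also has two families of time-periodic solutions indexed by an amplitude $\bt\in(0,1)$: the \emph{breathers}, of energy $16\bt$, and the \emph{wobbling kinks} \cite{Segur}, of energy $8+16\bt$. Breathers are orbitally stable, by Mu\~noz and Palacios \cite{MP}. Alejo, Mu\~noz and Palacios \cite{AMP} proved the same for wobbling kinks under odd perturbations, and constructed a manifold of data which avoids them and on which the kink is asymptotically stable. Spatial weights also restore asymptotic stability \cite{CLL,LS,KY,CL}.

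These obstructions to decay are believed to be an accident of integrability. Here we ask what happens to them, dynamically, once integrability is broken. In short, the answer is the following.

\begin{thm}\label{MT}
A symmetric solution of \eqref{eq} which starts sufficiently close to a nonresonant breather or wobbling kink is, for $0\le t\le\tau_0\delta^{-2}$, the sum of a member of the same family and of radiation of uniform size $O(\delta^{1/2})$. Up to an error $O(\delta^{1/2})$, its amplitude solves
\[
\frac{d}{dt}(16\bt)=-\delta^2\,\Gamma(\bt),
\]
where $\Gamma\geq0$ is given by the Fermi golden rule \eqref{Gamma}. The constant $\tau_0>0$ does not depend on $\delta$.
\end{thm}

The precise statement is Theorem \ref{MT2}. Neither smallness of $\bt$ nor spatial decay of the perturbation is assumed. If $\Gamma(\bt)>0$, the solution gives away a fixed fraction of its energy, however small $\delta$ is. Our second result verifies this condition in the main example.

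\begin{thm}\label{DSG}
Let $g$ be as in \eqref{dsg}. For breathers, $\Gamma(\bt)>0$ at every nonresonant $\bt$. For wobbling kinks, $\Gamma(\bt)>0$ for all small $\bt$, and for all $\bt\in(0,\sqrt3/2)$ outside a discrete subset.
\end{thm}

\subsection{Earlier work}
The law in Theorem \ref{MT} belongs to the formal soliton perturbation theory of McLaughlin and Scott \cite{MS}, Malomed and others; see the review by Kivshar and Malomed \cite{KiMa}. Segur and Kruskal \cite{SK} predicted the analogous, exponentially slow, decay for small $\phi^4$ breathers.

The rigorous theory has concerned the nonexistence of exactly periodic solutions. Birnir, McKean and Weinstein \cite{BMW} and Denzler \cite{D1,D2} showed that integrals of the type appearing in $\Gamma$ obstruct the persistence of SG breathers. For small breathers see Kichenassamy \cite{Ki}, Gomide, Guardia, Seara and Zeng \cite{GGSZ}, and Kowalczyk and Martel \cite{KoMa}. Such results do not say whether a solution starting at a breather ever leaves its neighborhood. To our knowledge, Theorem \ref{MT} is the first proof that it does, and the first determination of the rate.

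Radiation damping is well understood for \emph{small} oscillations of a static state, following Sigal \cite{Si} and Soffer and Weinstein \cite{SW}. For kinks in the energy space see \cite{KMM}. In particular the double sine-Gordon kink is asymptotically stable for both signs of small $\delta$, by Kowalczyk, Martel, Mu\~noz and Van Den Bosch \cite{KMMV} and by Chen, Li and Yang \cite{CLY}. The size of the admissible perturbations in these theorems depends on $\delta$. In Theorem \ref{MT} the oscillation has size one, and infinitely many of its harmonics radiate.

\subsection{Ideas of the proof}
Gronwall's lemma only reaches times $\log(1/\delta)$. At time $\delta^{-2}$ there are three difficulties.

First, the linearized equation has a threshold resonance, so its local decay is too weak to handle quadratic terms. We remove these terms exactly by B\"acklund transformations (BT). Their use as changes of variables in stability problems is taken from \cite{MiPe,HW,MP,AMP}. What remains of the resonance is a single harmonic oscillator, which we eliminate by averaging.

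Second, the radiation has amplitude $\delta$ and length $\delta^{-2}$, so its cubic self-interaction has an effect of order one. We describe it by weakly nonlinear geometric optics, as in \cite{JMR}.

Third, the phase of the radiation records the past phase of the breather, and the latter cannot be predicted within $O(1)$. We therefore compute the phase of the ansatz from the solution itself, through a causal filter of width comparable to $\delta^{-1}$. At this width, the feedback from the error to the ansatz is small.

\begin{rem}[What is not proved]
The constant $\tau_0$ is small, so we do not follow the decay to its end. Waves emitted later travel faster, and our ansatz cannot be continued past the crossing of their rays. We also use parity, and we prove nothing about $t\to\infty$ or about the $\phi^4$ model.
\end{rem}

\subsection*{Organization of this article}
Section \ref{S2} defines $\Gamma$ and restates Theorem \ref{MT}. Section \ref{S3} builds coordinates from the BT. Section \ref{S4} contains the linear theory, Section \ref{S5} the modulation equations, and Section \ref{S6} the construction of the outgoing wave. The proof is completed in Section \ref{S7}. Theorem \ref{DSG} is proved in Appendix \ref{App}.

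\section{Breathers, wobbling kinks and resonances: Theorem \ref{MT} revisited}\label{S2}

Set $\om=\om(\bt)=\sqrt{1-\bt^2}$. The breather and wobbling kink profiles are
\begin{align*}
B(\theta,\bt)&=4\arctan\frac{\bt\sin\theta}{\om\cosh\bt x},\\
W(\theta,\bt)&=Q+4\arctan\frac{\bt(\sinh x\cos\theta-\sinh\bt x)}{\cosh x\cosh\bt x-\bt\sinh x\sinh\bt x-\bt\cos\theta}.
\end{align*}
They solve SG when $\theta=\om t$. The letter $U$ stands for either of them, and $\vec U=(U,\om\pa_\theta U)$. We call $\vec\phi$ \emph{symmetric} if $\vec\phi-\vec U$ is even when $U=B$, and odd when $U=W$. The flow of \eqref{eq} preserves this property. We call $\bt$ \emph{nonresonant} if $1/\om(\bt)$ is not an integer, so that no harmonic lies at the edge of the continuous spectrum.

The harmonic $k\geq1$ radiates if $k\om>1$, with wave number $\mu_k=\sqrt{k^2\om^2-1}$. Let $f_k(\theta,x)$ be a solution of
\begin{equation}\label{lin}
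\mathcal Lf_k:=(\om^2\pa_\theta^2-\pa_x^2+\cos U)f_k=0
\end{equation}
which is $2\pi$-periodic in $\theta$, even if $U=B$ and odd if $U=W$, and asymptotic (with its derivative) to $e^{-ik\theta}\cos(\mu_kx+\gamma_k)$ as $x\to+\infty$, for some $\gamma_k\in\R$. Define
\begin{equation}\label{Gamma}
m_k=\frac1{2\pi}\int_0^{2\pi}\!\!\int_\R g(U)f_k\,dx\,d\theta,\qquad
\Gamma(\bt)=\sum_{k\om>1}\frac{k\om}{\mu_k}\,|m_k|^2 .
\end{equation}
By Lemma \ref{response}, $f_k$ exists, $|m_k|$ does not depend on its choice, and $\Gamma$ is smooth on the nonresonant set.

\begin{thm}[Decay law]\label{MT2}
Let $U\in\{B,W\}$, let $\bt_0\in(0,1)$ be nonresonant, and let $\bar\bt(\tau)$ solve
\[
16\,\bar\bt'=-\Gamma(\bar\bt),\qquad\bar\bt(0)=\bt_0 .
\]
There are $\tau_0,c_0,C_0,\delta_0>0$ with the following property. Let $0<\delta<\delta_0$, and let $\phi$ be a symmetric solution of \eqref{eq} such that
\[
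d(t):=\inf_\theta\|\vec\phi(t)-\vec U(\theta,\bt_0)\|_{H^1\times L^2}\quad\text{satisfies}\quad d(0)\le c_0\delta^{1/2}.
\]
Then there is a continuous function $\theta(t)$ such that, for $0\le t\le\tau_0\delta^{-2}$,
\begin{gather}
\sup_{x_0\in\R}\big\|\vec\phi(t)-\vec U\big(\theta(t),\bar\bt(\delta^2t)\big)\big\|_{(H^1\times L^2)(x_0,x_0+1)}\le C_0\delta^{1/2},\label{main1}\\
C_0^{-1}\Gamma(\bt_0)\,\delta^2t-C_0\delta^{1/2}\le d(t)^2\le C_0(\delta^2t+\delta).\label{main2}
\end{gather}
\end{thm}

\begin{rem}[Exit time]
Suppose $\Gamma(\bt_0)>0$ and fix a small $r>0$. By \eqref{main2}, for all small $\delta$, every such solution leaves the $r$-neighborhood of the periodic orbit, and does so at a time comparable to $r^2\delta^{-2}$.
\end{rem}

\section{B\"acklund transformations}\label{S3}

\subsection{Notation}
Let $\HH=(H^1\times L^2)(0,\infty)$, with norm $\|\cdot\|$. Its elements are identified with their even extensions. We write SG as $z'=\A z+\NN(z)$, where
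\[
\A z=(z_2,\pa_x^2z_1-z_1),\qquad\NN(z)=(0,z_1-\sin z_1).
\]
The Dirac mass at the origin is denoted by $\mathfrak d$. The parameters $\bt$ and $b$ stay in a small neighborhood of $\bt_0$.

A \emph{weight of rate $a$} is a function $m>0$ with $|m'|\le am$. We put
\[
\|z\|_m^2=\int_0^\infty m^2\big(z_1^2+(\pa_xz_1)^2+z_2^2\big),
\]
and $\|\xi\|_m=m(0)|\xi|$ if $\xi$ is finite dimensional. Fix $a_0>0$ much smaller than $\bt_0$ and than all numbers $\sqrt{1-k^2\om(\bt_0)^2}$ with $k\om(\bt_0)<1$. The norms $\|\cdot\|_\pm$ correspond to $m=e^{\pm a_0x/4}$, and $\|\cdot\|_{(j)}$, $j=0,1,2,\dots$, to $m=e^{-a_0|x-j|/4}$. Finally,
\[
\|z\|_*=\sup_j\|z\|_{(j)},\qquad\|z\|_\flat=\inf_{\xi\in\R^2}\|z-\xi\|_- .
\]

\begin{defn}
A smooth map $\mathcal F$ is \emph{quasi-local} if for every $j\ge1$, uniformly on its domain,
\[
\|D^j\mathcal F[h_1,\dots,h_j]\|_{m_1\cdots m_j}\lesssim\|h_1\|_{m_1}\cdots\|h_j\|_{m_j}
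\]
whenever the rates of the weights add up to at most $a_0$. If $\mathcal F$ depends on a parameter $b$, we require the same of all its $b$-derivatives.
\end{defn}

Compositions of quasi-local maps are quasi-local. A linear operator is called \emph{localized} if it is bounded from $\|\cdot\|_-$ to $\|\cdot\|_+$.

\subsection{Adding a breather}
The BT with parameter $a$ relates solutions $z$ and $\varphi$ of SG by
\begin{equation}\label{BT}
\varphi_x-z_t=\frac1a\sin\frac{\varphi+z}2+a\sin\frac{\varphi-z}2,\qquad
\varphi_t-z_x=\frac1a\sin\frac{\varphi+z}2-a\sin\frac{\varphi-z}2 .
\end{equation}
A breather is added by two BT with conjugate parameters \cite{Lamb,MP}. We use a real form of this composition, which has no singularities. Let $\om=\om(b)$, $\mathsf c=\cos(z/2)$, $\mathsf s=\sin(z/2)$, and for a unit vector $n\in\mathbb S^2$ set
\[
\mathsf p=\om\mathsf s+b\mathsf cn_2,\qquad\mathsf q=\om\mathsf c-b\mathsf sn_2,\qquad\mathsf D=\mathsf p^2+\mathsf q^2=\om^2+b^2n_2^2 .
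\]
Consider the system
\begin{align}
n_x&=\big(-n_3(\tfrac12z_t+b\mathsf cn_1),\ -n_3\mathsf p,\ \tfrac12z_tn_1+\om\mathsf sn_2+b\mathsf c(1-n_3^2)\big),\label{nx}\\
n_t&=\big(-\tfrac12z_xn_3-\om\mathsf cn_2+b\mathsf s(1-n_1^2),\ n_1\mathsf q,\ n_1(\tfrac12z_x-b\mathsf sn_3)\big).\label{nt}
\end{align}

\begin{lem}\label{darboux}
If $z$ solves SG, then \eqref{nx}--\eqref{nt} is compatible, and $u=z+4\arctan(bn_2/\om)$ solves SG. Moreover
\begin{equation}\label{ut}
u_t=z_t+\frac{4b\om n_1\mathsf q}{\mathsf D},\qquad u_x=z_x-\frac{4b\om n_3\mathsf p}{\mathsf D},
\end{equation}
and the energy densities of $u$ and $z$ differ by $\pa_x(8b\om n_3\mathsf q/\mathsf D)$.
\end{lem}

\begin{proof}
The system is \eqref{BT} with $a=b-i\om$, written in the variables $\zeta=\tan(\varphi/4)$, $n_1+in_2=2\zeta/(1+|\zeta|^2)$, $n_3=(|\zeta|^2-1)/(|\zeta|^2+1)$. Hence it is compatible. The second components of \eqref{nx} and \eqref{nt} give \eqref{ut}. With $\psi=\arctan(bn_2/\om)$ one has $\mathsf q+i\mathsf p=\sqrt{\mathsf D}\,e^{i(z/2+\psi)}$, and differentiating \eqref{ut} gives
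\[
4(\psi_{tt}-\psi_{xx})=-2\sin2\psi\,\cos(z+2\psi)=\sin z-\sin u .
\]
In the last assertion, both sides equal
\[
\frac{4b\om}{\mathsf D}(n_1\mathsf qz_t-n_3\mathsf pz_x)+\frac{8b^2\om^2}{\mathsf D^2}(n_1^2\mathsf q^2+n_3^2\mathsf p^2)+\frac{8b\om n_2\mathsf p\mathsf q}{\mathsf D^2}.\qedhere
\]
\end{proof}

Given $z=(z_1,z_2)\in\HH$ and $n^0\in\mathbb S^2$, solve \eqref{nx} on $x\ge0$ with $(z,z_t)=(z_1,z_2)$ and $n(0)=n^0$. Define $\Psi_b(n^0,z)=(u,u_t)$ by the formulas of the lemma. For $n^0=n_\theta:=(\cos\theta,\sin\theta,0)$ and $z=0$,
\begin{equation}\label{n0}
n=(\sech bx\cos\theta,\ \sech bx\sin\theta,\ \tanh bx),\qquad\Psi_b(n_\theta,0)=\vec B(\theta,b).
\end{equation}

\begin{lem}[Coordinates near the breather]\label{chart}
The following holds in a neighborhood of the circle $\{\vec B(\theta,\bt_0)\}$ in $\HH$.
\begin{enumerate}
\item[(a)] $\Psi_b$ is a quasi-local diffeomorphism, with quasi-local inverse $u\mapsto(n^0_b(u),\DD_b(u))$.
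\item[(b)] Each $u$ is uniquely written as $u=\Psi_\bt(n_\theta,z)$, with $z$ small, $\bt$ close to $\bt_0$ and $\theta\in\R/2\pi\mathbb Z$. The functions $\theta(u)$ and $\bt(u)$ are quasi-local, and
\begin{equation}\label{energy}
E[u]=16\bt+E[z].
\end{equation}
\item[(c)] Up to a localized operator, $\pa_bD\DD_b(\vec B(\theta,\bt))|_{b=\bt}\,D_z\Psi_\bt(n_\theta,0)$ is equal to
\[
K_\bt z(x):=\int_0^\infty\operatorname{sgn}(x-x')\,e^{-\bt|x-x'|}z(x')\,dx'.
\]
\end{enumerate}
\end{lem}

\begin{proof}
(a) Near $n=(0,0,1)$, in the coordinates $N=(n_1,n_2)$, the linear parts of \eqref{nx} and of $\Psi_b$ are
\begin{equation}\label{far}
N_x=-bN-\tfrac12(z_2,\om z_1),\qquad u=z+4b\,(n_2/\om,\,n_1).
\end{equation}
So this point is attracting. For $(n^0,z)$ close to $(n_\theta,0)$, the solution $n$ stays uniformly close to \eqref{n0}, $N\in H^1$, and the variational equation has a propagator of size $O(e^{-b(x-x')/2})$ for $x\ge x'$. Each derivative of $n$ with respect to $(n^0,z,b)$ solves this equation. Its source is a sum of products of lower derivatives and of the $h_i$, in which at most one factor lies only in $L^2$. Since $m(x)\le m(x')e^{a_0|x-x'|}$, Young's inequality and induction show that $\Psi_b$ is quasi-local.

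To invert $D\Psi_b(n_\theta,0)$, use the formulas for $u$ and $u_t$ to express the variation $\dot z$ in terms of $\dot u$ and $\dot n$, and substitute in the variational equation. This gives $\dot n_x=\mathsf M(x)\dot n+O(1)\dot u$. By \eqref{far}, $\mathsf M(x)$ converges exponentially to $+b\,\mathrm{Id}$. Thus there is exactly one square integrable solution, found by integrating from $+\infty$, and it obeys the weighted bounds. By a Neumann series the same is true at nearby points. The inverse function theorem and the chain rule give (a).

(b) For $u=\Psi_b(n_\theta,z)$ we have $n_3(0)=0$ and $n(\infty)=(0,0,1)$, so Lemma \ref{darboux} gives $E[u]=16b+E[z]$. In particular $\pa_\bt\vec B$ is not in the range of the differential of $(\theta,z)\mapsto\Psi_\bt(n_\theta,z)$ at $z=0$. Differentiating $\Psi_b(n_b^0(\vec B),\DD_b(\vec B))=\vec B$ in $b$, we see that the third component of $n^0_b(\vec B)$ has a simple zero at $b=\bt$. Now apply the implicit function theorem.

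(c) The coefficients of the linearized equations converge exponentially to those of \eqref{far}. Therefore, up to localized operators depending smoothly on the parameters, $D_z\Psi_b$ and $D\DD_b$ are the half-line convolutions with symbols
\begin{equation}\label{Mb}
M_b=\frac{\pa_x-b}{\pa_x+b}\qquad\text{and}\qquad M_b^{-1}.
\end{equation}
Finally $(\pa_bM_b^{-1})M_b=2\pa_x/(\pa_x^2-b^2)$, which is the symbol of $K_b$.
\end{proof}

Since $\DD_b(\vec B(\theta,b))=0$, part (a) shows that $\DD_b(\vec B(\theta,\bt))$ and its parameter derivatives have finite norm with the weight $e^{a_0x}$.

Let $u\in H^2\times H^1$ be even and $Z=\DD_b(u)$. Extend $Z$ from the half-line to an element of $(H^2\times H^1)(\R)$, solve SG, apply Lemma \ref{darboux} and differentiate at $t=0$. This shows that $D\DD_b$ carries the SG vector field to itself on $x>0$. For even extensions the result reads
\begin{equation}\label{intertwine}
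D\DD_b(u)\big[\A u+\NN(u)\big]=\A Z+\NN(Z)-2\gamma_b(u)\,(0,\mathfrak d),\qquad\gamma_b(u):=\frac{4b\om n_3\mathsf p}{\mathsf D}\Big|_{x=0}.
\end{equation}
Indeed $\gamma_b(u)=\pa_xZ_1(0^+)$ by \eqref{ut}. The function $\gamma_b$ is quasi-local and vanishes for $b=\bt(u)$.

\subsection{Adding a kink}
If $U=B$, let $\TT$ be the identity. If $U=W$, we follow \cite[Section 4]{AMP} and define $\vec\phi=\TT u$ by \eqref{BT} with $a=1$:
\begin{equation}\label{T}
\phi_x=u_2+2\sin\frac\phi2\cos\frac{u_1}2,\quad\phi(0)=\pi,\qquad\phi_t=\pa_xu_1+2\cos\frac\phi2\sin\frac{u_1}2 .
\end{equation}
Then $\TT\vec B=\vec W$ \cite[Lemma 4.3]{AMP}, and $\TT$ maps even solutions of SG to symmetric ones. The value $2\pi$ is attracting for the first equation. The last equation, read as an equation for $u_1$, is repelling at $+\infty$. So the proof of Lemma \ref{chart}(a) shows that $\TT$ and $\TT^{-1}$ are quasi-local diffeomorphisms. The energy densities differ by $-4\pa_x(\cos\frac\phi2\cos\frac{u_1}2)$, whence $E[\TT u]=E[u]+8$.

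In both cases $u=\TT^{-1}\vec\phi$ turns \eqref{eq} into
\[
u'=\A u+\NN(u)+\delta V(u),\qquad V(u)=D\TT(u)^{-1}(0,g(\phi)).
\]
The map $V$ is quasi-local and $V(\vec B)$ decays exponentially. Since $g$ vanishes to third order at the vacua, $|g(h)|\lesssim|h|^3$ and $|g(U+h)-g(U)-g(h)|\lesssim e^{-a_0x}|h|$. Also $\|\phi-U\|_{L^\infty(j,j+1)}\lesssim\|z\|_{(j)}$. Consequently
\begin{equation}\label{V}
V(u)=V(\vec B(\theta,\bt))+V_1+V_3,\qquad\|V_1\|_+\lesssim\|z\|_-,\qquad\|V_3\|^2\lesssim\sum_j\|z\|_{(j)}^6 .
\end{equation}
Here and below, the difference of two differentials applied to a decaying function is estimated by quasi-locality with $m_1=e^{-a_0x/4}$ and $m_2=e^{a_0x/2}$.

By \eqref{nt} at $x=0$ and \eqref{intertwine}, the equation in the new coordinates is
\begin{equation}\label{system}
\begin{aligned}
\theta'&=\om\cos\tfrac12z_1(t,0)-\bt\sin\theta\,\sin\tfrac12z_1(t,0)+\delta\mathsf Z,\\
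\bt'&=\delta\mathsf Y,\qquad\qquad z'=\A z+\NN(z)+\delta\mathsf X,
\end{aligned}
\end{equation}
where $\mathsf Z=D\theta\,V$, $\mathsf Y=D\bt\,V$ and $\mathsf X=D\DD_\bt V+\mathsf Y\pa_b\DD_\bt$ are quasi-local in $z$. We denote their values at $z=0$ by $\mathsf Z_0$, $\mathsf Y_0$ and $S$. These are smooth functions of $(\theta,\bt)$, and $S$ decays exponentially. By \eqref{energy}, $16\mathsf Y_0=\om\pa_\theta\int G(U)$, so $\mathsf Y_0$ has mean zero in $\theta$.

\section{Linear estimates and the periodic response}\label{S4}

\subsection{Local smoothing with a resonance}
The constants are the threshold resonance of $\A$. The next lemma, a variant of Kato's smoothing estimates \cite{Kato}, says that they are responsible for all the loss in local decay. For $L\geq1$ and $T_*\le L^2$ define, on $[0,T_*]$,
\[
\|e\|_X=\|e\|_{L^\infty_t\HH}+\|e_1\|_{L^4_tL^\infty_x}+L^{-1/2}\|e\|_{L^2_-}+\|e\|_{L^2_\flat},
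\]
where $L^2_\pm$, $L^2_\flat$ denote the $L^2_t$ norms of $\|\cdot\|_\pm$, $\|\cdot\|_\flat$. A source may contain a term $\gamma(t)(0,\mathfrak d)$, which adds $|\gamma(t)|$ to its norm $\|\cdot\|_+$.

\begin{lem}\label{linear}
Let $e$ be even and $e'=\A e+h_1+h_2+h_3$, where only $h_2$ may contain a Dirac mass, and $\int h_3\,dx=0$. Then
\[
\|e\|_X\lesssim\|e(0)\|+\|h_1\|_{L^1_t\HH}+L^{1/2}\|h_2\|_{L^2_+}+\|h_3\|_{L^2_+}.
\]
\end{lem}

\begin{proof}
First take $e(0)=0$ and a source $f=(f_1,f_2)$ equal to $h_2$ or $h_3$, extended by zero. Take the Laplace transform at $\lambda=L^{-2}+i\sigma$, keeping the same letters. Then
\[
e_1=R(\lambda f_1+f_2),\qquad e_2=\lambda e_1-f_1=R\big((\pa_x^2-1)f_1+\lambda f_2\big),
\]
where $R$ has kernel $e^{-\nu|x-x'|}/(2\nu)$, with $\nu^2=1+\lambda^2$ and $\re\nu>0$. Hence $e_1$, $\pa_xe_1$ and $e_2$ are bounded pointwise by $C(1+|\lambda|)|\nu|^{-1}\|f\|_+$. This factor is $O(1)$ for $|\sigma|\ge2$ and $O(L)$ for $|\sigma|\le2$. In the latter range the kernel is $(2\nu)^{-1}+O(|x-x'|)$ and has a bounded derivative. So $e$ is a constant vector plus a term of norm $\|\cdot\|_-\lesssim\|f\|_+$, and the constant vanishes if $\int f=0$. By Plancherel,
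\[
\|e\|_{L^2_\flat}\lesssim\|f\|_{L^2_+},\qquad\|e\|_{L^2_-}+\|e_2(\cdot,0)\|_{L^2_t}\lesssim L\|f\|_{L^2_+},
\]
and $\|e\|_{L^2_-}\lesssim\|f\|_{L^2_+}$ if $f=h_3$. The identity $\|e(t)\|^2=2\int_0^t\langle f,e\rangle_\HH$ now gives $\|e(t)\|\lesssim L^{1/2}\|h_2\|_{L^2_+}$, respectively $\|e(t)\|\lesssim\|h_3\|_{L^2_+}$.

The group $e^{t\A}$ is unitary. The duals of the last two bounds are
\[
\|e^{t\A}e^0\|_{L^2_-}\lesssim L^{1/2}\|e^0\|,\qquad\|e^{t\A}e^0\|_{L^2_\flat}\lesssim\|e^0\|.
\]
We also have the Strichartz estimate $\|(e^{t\A}e^0)_1\|_{L^4_tL^\infty_x}\lesssim\|e^0\|$ \cite{GV}. Minkowski's inequality handles $h_1$. The Christ--Kiselev lemma \cite{CK}, which applies because $4>2$, gives the Strichartz bound for $h_2$ and $h_3$.
\end{proof}

\subsection{The periodic response}
Fix smooth even functions $\chi$ and $\chi_2$. The first is supported in $[-1,1]$ and has integral one. The second equals $0$ for $|x|\le1$ and $1$ for $|x|\ge2$. For $\Omega>1$ and $\mu=\mu(\Omega)=\sqrt{\Omega^2-1}$ put
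\[
\Pi_\Omega=\chi_2e^{-i\mu|x|}+d_\Omega\chi,\qquad\sigma_\Omega=-\Pi_\Omega''-\mu^2\Pi_\Omega\in C_c^\infty(\R).
\]
We choose the number $d_\Omega$ so that $\int\sigma_\Omega=0$.

\begin{lem}\label{response}
For nonresonant $\bt$, the equation $(\om\pa_\theta-\A)w=S$ has a $2\pi$-periodic solution
\[
w(\theta,\bt)=w^{\mathrm{loc}}(\theta,\bt)+\re\sum_{k\om>1}c_k(\bt)e^{ik\theta}\,(\Pi_{k\om},\,ik\om\Pi_{k\om}).
\]
Here $w^{\mathrm{loc}}$ is smooth in $(\theta,\bt)$ for the norm $\|\cdot\|_+$, and the $c_k$ and their derivatives decay faster than any power of $k$. Moreover $f_k$ exists and $|m_k|=\mu_k|c_k|$, so that
\begin{equation}\label{Gamma2}
\Gamma=\sum_{k\om>1}k\om\mu_k|c_k|^2 .
\end{equation}
\end{lem}

\begin{proof}
The $k$th Fourier coefficient of the equation is $(-\pa_x^2+1-k^2\om^2)w_{k,1}=ik\om S_{k,1}+S_{k,2}$. Use the decaying Green function if $|k|\om<1$, the kernel $e^{-i\mu_k|x-x'|}/(2i\mu_k)$ if $k\om>1$, and its conjugate if $k\om<-1$. Since $S$ is smooth in $\theta$ and decays exponentially, this proves the first assertion.

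Now linearize \eqref{system} in $(\theta,\bt,z,\delta)$ at $z=0$, $\delta=0$:
\[
\om\pa_\theta\dot\theta=\om'(\bt)\dot\bt-\tfrac12\bt\sin\theta\,\dot z_1(0)+\mathsf Z_0,\qquad\om\pa_\theta\dot\bt=\mathsf Y_0,\qquad(\om\pa_\theta-\A)\dot z=S.
\]
Take $\dot z=w$. As $\mathsf Y_0$ has mean zero, $\dot\bt$ is periodic. As $\om'\ne0$, its mean can be chosen so that $\dot\theta$ is periodic too. Apply the differential of $(\theta,\bt,z)\mapsto\TT\Psi_\bt(n_\theta,z)$, which extends to bounded functions by quasi-locality. We get a periodic solution of $\mathcal LU_1=g(U)$. The same construction without sources, starting from $\dot z_1=e^{-ik\theta}\cos\mu_kx$, gives a solution of \eqref{lin}.

As $x\to+\infty$, the differential multiplies $e^{i(k\theta\pm\mu_kx)}$ by the symbol \eqref{Mb}. If $U=W$ there is a further factor $ik\om/(1\pm i\mu_k)$, by \eqref{T}. These factors have modulus one. So the second solution is an admissible $f_k$ up to a unimodular constant, and $U_1\sim\re\sum c_k'e^{i(k\theta-\mu_kx)}$ with $|c_k'|=|c_k|$. For any admissible $f_k$, Green's formula gives
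\[
m_k=\lim_{x\to+\infty}\frac1{\pi}\int_0^{2\pi}(U_1\pa_xf_k-f_k\pa_xU_1)\,d\theta=i\mu_kc_k'e^{i\gamma_k}.\qedhere
\]
\end{proof}

For later use, note that
\begin{equation}\label{wloc}
(\om\pa_\theta-\A)w^{\mathrm{loc}}=S-\Big(0,\re\sum c_k(\bt)e^{ik\theta}\sigma_{k\om}\Big).
\end{equation}

\section{Modulation of the data}\label{S5}

In this section $u(t)\in H^2\times H^1$ is a solution lying in the neighborhood of Lemma \ref{chart}. We lift $\theta(t)$ continuously to $\R$ and set
\[
r=z-\delta w(\theta,\bt),\qquad\Delta=\|r\|_\flat+(\delta+\|z\|_*)(\delta+\|z\|_-).
\]
The point of the next lemma is that $\Delta$ contains no term linear in the resonant part of $r$, except with a factor $\delta$.

\begin{lem}[Averaging]\label{averaging}
There are smooth functions $F$, $\om_1$ on the nonresonant set, depending only on $g$ and $U$, and $C^1$ functions $\tilde\theta(t)$, $\tilde\bt(t)$, such that
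\begin{gather*}
|\tilde\bt-\bt|\lesssim\delta,\qquad|\tilde\theta-\theta|\lesssim\delta+\|z\|_-,\\
\tilde\bt'=\delta^2F(\tilde\bt)+O(\delta\Delta),\qquad\tilde\theta'=\om(\tilde\bt)+\delta\om_1(\tilde\bt)+O(\Delta).
\end{gather*}
\end{lem}

\begin{proof}
By \eqref{system}, $|\theta'-\om|\lesssim\delta+\|z\|_-$, $|\bt'|\lesssim\delta$ and $\|\mathsf X-S\|_-\lesssim\|z\|_-$. Hence $\|r'-\A r\|_-\lesssim\Delta$. Let $\xi=\int\chi r\,dx\in\R^2$. Then $|\xi|\lesssim\delta+\|z\|_-$ and $\|r-\xi\|_-\lesssim\|r\|_\flat$. Since $\int\chi''=0$,
\[
\xi'=\mathbb J\xi+O(\Delta),\qquad\mathbb J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
\]
Expand \eqref{system} to first order in $z=\delta w+\xi+(r-\xi)$. We obtain
\[
\theta'=\om(\bt)+\delta p_1+q_1\cdot\xi+O(\Delta),\qquad\bt'=\delta\mathsf Y_0+\delta^2p_2+\delta q_2\cdot\xi+O(\delta\Delta),
\]
where $p_j$, $q_j$ denote smooth functions of $(\theta,\bt)$.

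For a scalar $p$ with $\theta$-average $\langle p\rangle$, let $p^\sharp$ be the mean zero solution of $\om\pa_\theta p^\sharp=p-\langle p\rangle$. For a vector $q$, let $q^\sharp$ solve $(\om\pa_\theta+\mathbb J^T)q^\sharp=q$. This is possible because $k\om\ne\pm1$ for all integers $k$. Along the solution,
\begin{equation}\label{cohom}
\frac d{dt}\big(\delta p^\sharp+q^\sharp\cdot\xi\big)=\delta\big(p-\langle p\rangle\big)+q\cdot\xi+O(\Delta).
\end{equation}
Using the expansion of $\theta'$, we find $(\bt-\delta\mathsf Y_0^\sharp)'=\delta^2p_3+\delta q_3\cdot\xi+O(\delta\Delta)$. Put
\[
\tilde\bt=\bt-\delta\mathsf Y_0^\sharp-\delta(\delta p_3^\sharp+q_3^\sharp\cdot\xi),\qquad F=\langle p_3\rangle .
\]
Then $\theta'=\om(\tilde\bt)+\delta p_4+q_1\cdot\xi+O(\Delta)$ with $p_4=p_1+\om'\mathsf Y_0^\sharp$. Put $\tilde\theta=\theta-\delta p_4^\sharp-q_1^\sharp\cdot\xi$ and $\om_1=\langle p_4\rangle$. The lemma follows from \eqref{cohom}.
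\end{proof}

The variable $z$ is not suited to global estimates. By \eqref{Mb}, the oscillations of $\bt(t)$ shake all the radiation, however distant. We therefore undo the BT with the averaged parameter, and set
\[
y=\DD_{\tilde\bt}(u)-\DD_{\tilde\bt}(\vec B(\theta,\bt)).
\]

\begin{lem}\label{yeq}
One has $\|y-z\|_m\lesssim\delta\|z\|_m$ for every weight of rate $a_0$, and
\[
y'=\A y+\NN(y)+\delta S(\theta,\bt)+\tilde\bt'\,\mathcal K+R_1+R_2,
\]
where
\[
\|\mathcal K-K_\bt z\|\lesssim\delta+\|z\|_*,\qquad\|R_1\|\lesssim\delta\Big(\sum_j\|z\|_{(j)}^6\Big)^{1/2},\qquad\|R_2\|_+\lesssim\delta(\delta+\|z\|_-).
\]
\end{lem}

\begin{proof}
Write $\vec B=\vec B(\theta,\bt)$. The first bound follows from $y-z=\int_\bt^{\tilde\bt}(\pa_b\DD_b(u)-\pa_b\DD_b(\vec B))\,db$. In the same way, $|\gamma_{\tilde\bt}(u)-\gamma_{\tilde\bt}(\vec B)|\lesssim\delta\|z\|_-$.

Let $\ell=\DD_{\tilde\bt}(\vec B)$, so that $\|\ell\|_++\|\pa_\theta\ell\|_+\lesssim\delta$, also with the weight $e^{a_0x}$. Apply \eqref{intertwine} to $u$ and to $\vec B$, and subtract. With $\mathcal K=\pa_b\DD_{\tilde\bt}(u)-\pa_b\DD_{\tilde\bt}(\vec B)$ we get
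\begin{align*}
y'={}&\A y+\NN(y+\ell)-\NN(\ell)+\tilde\bt'\mathcal K-2\big(\gamma_{\tilde\bt}(u)-\gamma_{\tilde\bt}(\vec B)\big)(0,\mathfrak d)-(\theta'-\om)\pa_\theta\ell\\
&+\delta D\DD_{\tilde\bt}(u)V(u)-\delta\mathsf Y\,D\DD_{\tilde\bt}(\vec B)\pa_\bt\vec B.
\end{align*}
The Dirac term, $(\theta'-\om)\pa_\theta\ell$ and $\NN(y+\ell)-\NN(\ell)-\NN(y)$ satisfy the bound for $R_2$. Differentiating $\DD_\bt(\vec B(\theta,\bt))=0$ gives $D\DD_\bt(\vec B)\pa_\bt\vec B=-\pa_b\DD_\bt(\vec B)$. So by \eqref{V} the second line equals $\delta S+R_1$, with $R_1=\delta D\DD_{\tilde\bt}(u)V_3$, plus terms of type $R_2$.

Finally, expand $\mathcal K$ in $z$. By Lemma \ref{chart}(c), its linear part is $K_\bt z+O(\|z\|_-+\delta\|z\|)$. By quasi-locality, the remainder has norm $\lesssim(\sum_j\|z\|_{(j)}^4)^{1/2}\lesssim\|z\|_*\|z\|$.
\end{proof}

\section{Construction of the outgoing wave}\label{S6}

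We shall choose a large $M$, then a small $\ve$ (in particular $M\ve\ll1$), and then $\delta\le\ve^3$. Set
\[
L=\ve/\delta,\qquad T=L^2,\qquad\eta=\delta L^{1/2}=(\ve\delta)^{1/2}.
\]
The following relations are used constantly:
\[
\delta L=\ve,\qquad\delta^2T=\ve^2,\qquad L^{1/2}\eta=\ve,\qquad\delta\le\ve\eta .
\]
Implicit constants do not depend on $M$, $\ve$, $\delta$, except that those in $\lesssim_M$ and $O_M$ may depend on $M$. In this section we assume that, for some $T_*\le T$,
\begin{equation}\label{boot1}
\|\Delta\|_{L^2(0,T_*)}\le M\eta .
\end{equation}

\subsection{The phase}
Define reference parameters on $[-L,T]$ by
\[
\hat\bt'=\delta^2F(\hat\bt),\qquad\hat\vt'=(\om+\delta\om_1)(\hat\bt),\qquad(\hat\vt,\hat\bt)(0)=(\tilde\theta,\tilde\bt)(0).
\]
Lemma \ref{averaging}, Cauchy--Schwarz and Gronwall's lemma give
\begin{equation}\label{betahat}
|\tilde\bt-\hat\bt|\lesssim\delta LM\eta=\ve M\eta .
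\end{equation}
Let $a=\tilde\theta-\hat\vt$ for $t\geq0$, and $a=0$ for $t\le0$. This function need not be small. However, $a'=\alpha_1+\alpha_2$ with $\alpha_1=(\om+\delta\om_1)(\tilde\bt)-(\om+\delta\om_1)(\hat\bt)$ for $t\ge0$, and
\[
\alpha_1(0)=0,\qquad\|\alpha_1'\|_{L^2}\lesssim M\eta/L,\qquad\|\alpha_2\|_{L^2}\lesssim M\eta .
\]
Take $\varrho\in C_c^\infty((0,1))$ with $\int\varrho=1$ and $\int t\varrho=0$. Define
\[
a_L=L^{-1}\varrho(\cdot/L)*a,\qquad\vt=\hat\vt+a_L .
\]
The value $\vt(t)$ depends only on the solution up to time $t$, and $\vt=\hat\vt$ for $t\le0$. The first two primitives of $\mathfrak d-\varrho$ have compact support. Hence Young's inequality gives, on $[-L,T_*]$,
\begin{equation}\label{filter}
\begin{gathered}
\|a-a_L\|_{L^2}\lesssim M\eta L,\qquad\|a_L'\|_{L^\infty}\lesssim M\eta,\qquad\|a_L''\|_{L^2}\lesssim M\eta/L,\\
|\vt''|\lesssim M\ve/T,\qquad|\vt'''|\lesssim M\ve/(TL).
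\end{gathered}
\end{equation}

\subsection{The rays}
From now on $k$ and $l$ run over the radiating harmonics of $\bt_0$. Bounds on phases may grow polynomially in these indices. Bounds on amplitudes carry the rapid decay of $c_k$, so that all sums converge. We do not display these factors.

Let $v(\Omega)=\mu(\Omega)/\Omega$ be the group velocity. For $x\ge0$ and $t\le T_*$, define the emission time $s=s_k(t,x)\ge-L$ by
\[
t=s+x/v(k\vt'(s)).
\]
Put $\Omega_k=k\vt'(s_k)$ and, in this section and the next, $\mu_k=\mu(\Omega_k)$, $v_k=v(\Omega_k)$. The $s$-derivative of the right side is $J_k=1-xk\vt''(s_k)/\mu_k^3$. As $x\le2T$, we have $J_k=1+O(M\ve)$ uniformly in $k$. Thus the rays do not cross, and $s_k$ is well defined behind the ray $s=-L$, with $\pa_ts_k=1/J_k$ and $\pa_xs_k=-1/(v_kJ_k)$. The phase
\[
\varphi_k=k\vt(s_k)+\Omega_k(t-s_k)-\mu_kx
\]
satisfies, with $\Box=\pa_t^2-\pa_x^2$,
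\begin{equation}\label{eik}
\pa_t\varphi_k=\Omega_k,\qquad\pa_x\varphi_k=-\mu_k,\qquad\Box\varphi_k=-\frac{k\vt''(s_k)}{\mu_k^2J_k}.
\end{equation}
Treating $k$ as a continuous variable, one finds $\pa_k\Omega_k=\vt'(s_k)/J_k$. Therefore, at any point where both are defined,
\begin{equation}\label{sep}
|\Omega_k-\Omega_l|\gtrsim|k-l|,\qquad|v_k-v_l|\gtrsim(kl)^{-3}\quad(k\ne l).
\end{equation}

Hats denote the same objects built from $\hat\vt$. They coincide with the unhatted ones on the \emph{front} $Z_k=\{-L\le s_k\le0\}$, whose width is $O(L)$. In general, $|s_k-\hat s_k|\lesssim TM\eta$ by \eqref{filter}. Since $\hat\vt''=O(\delta^2)$ and $\hat\vt'''=O(\delta^4)$, it follows that $|\Box\varphi_k-\Box\hat\varphi_k|\lesssim|a_L''(s_k)|+\delta^2M\eta$, and
\begin{equation}\label{compare}
|\Omega_k-\hat\Omega_k|\lesssim M\eta,\qquad\|\Box\varphi_k-\Box\hat\varphi_k\|_{L^2_x}\lesssim M\eta/L .
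\end{equation}

\subsection{The amplitudes}
These are built on the reference rays. Let $\chi_1$ be smooth, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[-\frac12,\infty)$. Set
\[
A_k=\delta\,c_k(\hat\bt(\hat s_k))\,\chi_1(\hat s_k/L)\,\hat J_k^{-1/2}e^{i\psi_k},
\]
extended by zero ahead of the front. The real phase $\psi_k$ vanishes at $x=0$ and solves
\[
-2(\hat\Omega_k\pa_t+\hat\mu_k\pa_x)\psi_k=\Lambda_k:=\frac18|A_k|^2+\frac14\sum_{l\ne k}|A_l|^2-\frac{4\delta^2F(\hat\bt)\hat\Omega_k\hat\mu_k}{\hat\mu_k^2+\hat\bt^2},
\]
with $\hat\bt=\hat\bt(t)$. Note that $\Lambda_k$ does not involve the $\psi_l$. By \eqref{eik},
\begin{equation}\label{transport}
2i(\hat\Omega_k\pa_t+\hat\mu_k\pa_x)A_k+i(\Box\hat\varphi_k)A_k=\Lambda_kA_k .
\end{equation}

\begin{lem}\label{amp}
Writing $\pa$ for $\pa_t$ or $\pa_x$,
\[
|A_k|\lesssim\delta,\qquad|\pa A_k|\lesssim\delta\big(\delta^2+L^{-1}\mathbf 1_{Z_k}\big),\qquad|\pa^2A_k|\lesssim\delta\big(\delta^2L^{-1}+L^{-2}\mathbf 1_{Z_k}\big).
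\]
\end{lem}

\begin{proof}
Only $\psi_k$ needs an argument. It is the integral of $-\Lambda_k/(2\hat\Omega_k)$ along a ray, over a time at most $2T$. For $j=1,2$ we have $|\pa^j|A_l|^2|\lesssim\delta^2(\delta^{2j}+L^{-j}\mathbf 1_{Z_l})$, and the $j$th derivatives of the last term of $\Lambda_k$ are $O(\delta^{2+2j})$. Along a $k$-ray, $\hat s_l$ changes at the rate $(1-\hat v_k/\hat v_l)/\hat J_l$. By \eqref{sep}, the ray spends a time $O(L(kl)^3)$ in $Z_l$ when $l\ne k$. It lies either entirely inside or entirely outside $Z_k$. Differentiating under the integral gives
\[
|\pa\psi_k|\lesssim\delta^2+\delta^2L\,\mathbf 1_{Z_k},\qquad|\pa^2\psi_k|\lesssim\delta^2L^{-1}+\delta^2\mathbf 1_{Z_k},
\]
and the lemma follows since $\delta\le L^{-1}$.
\end{proof}

Put $A_{-k}=\overline{A_k}$, $\varphi_{-k}=-\varphi_k$ and $Y=\re\sum_{k>0}A_ke^{i\varphi_k}$. In the expansion of $Y^3/6$, the triples containing two opposite indices produce exactly the first two terms of $\Lambda_k$. For any other triple let $\Phi=\varphi_{k_1}+\varphi_{k_2}+\varphi_{k_3}$ and $P=1-\Phi_t^2+\Phi_x^2$. If the three indices have the same sign, then $|P|\ge8$. If $k_1,k_2>0>k_3$, write $\Omega_{|k_j|}=\cosh\rho_j$ with $\rho_j>0$. Then
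\[
P=8\cosh\frac{\rho_1-\rho_2}2\,\sinh\frac{\rho_1-\rho_3}2\,\sinh\frac{\rho_2-\rho_3}2 .
\]
By \eqref{sep}, $1/P$ is polynomially bounded in the indices. Summing over these nonresonant triples, we define
\[
Y^{(3)}=\frac1{48}\sum A_{k_1}A_{k_2}A_{k_3}\,P^{-1}e^{i\Phi}.
\]

\subsection{The ansatz}
The symbol of $K_{\hat\bt}$ at $e^{-i\hat\mu_kx}$ is $\kappa_k=2i\hat\mu_k/(\hat\mu_k^2+\hat\bt^2)$. Define
\begin{gather*}
Y^f=\chi_2\,(Y+Y^{(3)})+\delta\chi\re\sum d_{k\vt'}\,c_k(\hat\bt)e^{ik\vt},\qquad Y^\kappa=\chi_2\re\sum\kappa_kA_ke^{i\varphi_k},\\
\ya=\delta w^{\mathrm{loc}}(\theta,\bt)+\big(Y^f,\ \pa_tY^f-\delta^2F(\hat\bt)Y^\kappa\big).
\end{gather*}
For $0\le t\le T_*$,
\begin{equation}\label{size}
\|\ya\|_*\lesssim\delta,\qquad\|\ya\|\lesssim\delta(t+L)^{1/2},\qquad\sum_j\|\ya\|_{(j)}^6\lesssim\delta^6T .
\end{equation}

\begin{prop}\label{residual}
Let $\Xi=|\theta-\vt|+|\bt-\hat\bt|+|\vt'-\om(\bt)|$. Then
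\begin{equation}\label{near}
\|\ya-\delta w(\theta,\bt)\|_-\lesssim\delta\,\Xi+\delta/T,
\end{equation}
and
\[
(\ya)'=\A\ya+\NN(\ya)+\delta S(\theta,\bt)+\delta^2F(\hat\bt)K_{\hat\bt}\ya+H_1+H_2+H_3,
\]
where $\int H_3\,dx=0$ and
\[
\|H_1\|_{L^1_t\HH}\le C\eta+O_M(\ve\eta),\qquad\|H_2\|_+\lesssim\delta(\delta+\|z\|_-),\qquad\|H_3\|_+\lesssim\delta\,\Xi .
\]
\end{prop}

\begin{proof}
\textbf{Step 1. Terms near the origin.} By \eqref{filter}, \eqref{eik} and Lemma \ref{amp}, for $t\geq0$ and $x\geq0$,
\[
A_ke^{i\varphi_k}=\delta c_k(\hat\bt(t))\,e^{ik\vt(t)-i\mu(k\vt'(t))x}+O\big(\delta(1+x^2)/T\big).
\]
The same holds for $\pa_t$ and $\pa_x$ of the left side, with the main term multiplied by $ik\vt'(t)$ and $-i\mu(k\vt'(t))$ respectively. This gives \eqref{near}.

It also identifies the terms of $(\Box+1)Y^f$ that contain $\chi$ or a derivative of $\chi_2$. Their sum is $\delta\re\sum c_k(\hat\bt)e^{ik\vt}\sigma_{k\vt'}+O(\delta/T)$. By \eqref{wloc}, these terms and $\delta w^{\mathrm{loc}}$ produce $\delta S+H_2+H_3$, with
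\begin{gather*}
H_2=\delta\big((\theta'-\om)\pa_\theta+\bt'\pa_\bt\big)w^{\mathrm{loc}},\\
H_3=\delta\Big(0,\re\sum\big(c_k(\hat\bt)e^{ik\vt}\sigma_{k\vt'}-c_k(\bt)e^{ik\theta}\sigma_{k\om(\bt)}\big)\Big).
\end{gather*}
Both have the stated properties. The localized error $O(\delta/T)$ has $L^1_t\HH$ norm $O(\delta)=O(\ve\eta)$. So do all localized cubic terms, since $\delta^3\le\delta/T$.

\smallskip
\textbf{Step 2. The term $K_{\hat\bt}\ya$.} It carries a factor $\delta^2$, and $\delta^2T=\ve^2$. So it is enough to compute it up to $O_M(\eta)$ in $\HH$. The kernel of $K_{\hat\bt}$ decays exponentially. By Lemma \ref{amp} and \eqref{compare}, to this accuracy $K_{\hat\bt}\ya_1$ equals $Y^\kappa$, while both $K_{\hat\bt}\ya_2$ and $\pa_tY^\kappa$ equal $\chi_2\re\sum i\hat\Omega_k\kappa_kA_ke^{i\varphi_k}$. This settles the first component of the equation. In the second component it leaves the potential $2i\delta^2F(\hat\bt)\hat\Omega_k\kappa_k$, which is the last term of $\Lambda_k$.

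\smallskip
\textbf{Step 3. The main wave.} By \eqref{eik} and \eqref{transport},
\begin{align*}
e^{-i\varphi_k}(\Box+1-\Lambda_k)(A_ke^{i\varphi_k})={}&\Box A_k+2i\big((\Omega_k-\hat\Omega_k)\pa_t+(\mu_k-\hat\mu_k)\pa_x\big)A_k\\
&+i(\Box\varphi_k-\Box\hat\varphi_k)A_k .
\end{align*}
The second term vanishes on $Z_k$. By Lemma \ref{amp} and \eqref{compare}, the $L^1_tL^2_x$ norms of the three terms are bounded, respectively, by constants times
\[
T\delta(\delta^2+L^{-3/2})\lesssim\eta,\qquad TM\eta\,\delta^3L=M\ve^3\eta,\qquad T\delta M\eta/L=M\ve\eta .
\]

\smallskip
\textbf{Step 4. The other nonlinear terms.} The coefficients in $Y^{(3)}$ are $O(\delta^3)$. By Lemma \ref{amp} and \eqref{filter}, their first and second derivatives are $O(\delta^3/L)$, and $\Box\Phi=O(1/T)$. So $(\Box+1)Y^{(3)}$ equals the nonresonant part of $Y^3/6$ up to $O(\delta^3/L)$. The remaining terms of $\NN(\ya)$ are $O(\delta^5)$. These errors are supported in $|x|\le2T$. Their $L^1_tL^2_x$ norm is $O(T\delta^3)=O(\ve\eta)$.
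\end{proof}

\section{End of proof of Theorem \ref{MT2}}\label{S7}

We take $\tau_0=\ve^2$ and $c_0=\ve^{1/2}$, so that $d(0)\le\eta$. The flow is continuous in the energy space on bounded time intervals, and $\theta$, $\bt$, $z$ are continuous functions of $\vec\phi$. It therefore suffices to treat symmetric data of class $H^2\times H^1$ with $d(0)\le2\eta$.

\smallskip
\textbf{Step 1. The bootstrap hypothesis.} Let $e=y-\ya$. Suppose that on $[0,T_*]$ the solution stays in the neighborhood of Lemma \ref{chart}, that \eqref{boot1} holds, and that $\|e\|_X\le M\eta$. By Lemma \ref{yeq} and \eqref{size},
\begin{equation}\label{zb}
\|z\|_*\lesssim M\eta,\quad\|z\|\lesssim\delta t^{1/2}+M\eta,\quad\|z\|_{L^2_-}\lesssim M\ve,\quad\sum_j\|z\|_{(j)}^6\lesssim\delta^6T+M^6\eta^6 .
\end{equation}
Lemma \ref{averaging}, \eqref{betahat} and \eqref{filter} then give
\begin{equation}\label{Xi}
\delta\|\Xi\|_{L^2_t}\lesssim\delta(M\ve+M\eta L)\lesssim M\ve\eta .
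\end{equation}

\smallskip
\textbf{Step 2. The error.} Subtracting Proposition \ref{residual} from Lemma \ref{yeq}, we get $e'=\A e+h_1+h_2+h_3$, with $h_2=R_2-H_2$, $h_3=-H_3$ and
\[
h_1=\NN(y)-\NN(\ya)+\big(\tilde\bt'-\delta^2F(\hat\bt)\big)\mathcal K+\delta^2F(\hat\bt)\big(\mathcal K-K_{\hat\bt}\ya\big)+R_1-H_1 .
\]
We estimate the terms of $h_1$ in $L^1_t\HH$. Since $|\NN(y)-\NN(\ya)|\lesssim(\delta^2+e_1^2)|e_1|$, the first difference is bounded by a constant times
\[
\big(\delta^2T+T^{1/2}\|e_1\|_{L^4_tL^\infty_x}^2\big)M\eta\lesssim_M\ve^2\eta .
\]
We have $|\tilde\bt'-\delta^2F(\hat\bt)|\lesssim\delta\Delta+\delta^2M\eta$ and $\|\mathcal K\|\lesssim1$, so the next term is $O_M(\ve\eta)$. By Lemma \ref{yeq},
\[
\|\mathcal K-K_{\hat\bt}\ya\|\lesssim\delta+\|z\|_*+|\bt-\hat\bt|+\|z-\ya\|\lesssim M\eta,
\]
so the third is $O_M(\ve^2\eta)$. Finally, $\|R_1\|_{L^1_t\HH}\lesssim_M\delta T(\delta^3L+\eta^3)\lesssim\ve^3\eta$.

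By \eqref{zb} and \eqref{Xi},
\[
L^{1/2}\|h_2\|_{L^2_+}\lesssim L^{1/2}\delta M\ve=M\ve\eta,\qquad\|h_3\|_{L^2_+}\lesssim M\ve\eta .
\]
Also $\|e(0)\|\lesssim\|z(0)\|+\|\ya(0)\|\lesssim\eta$. Lemma \ref{linear} yields
\[
\|e\|_X\le C_1\eta+O_M(\ve\eta),
\]
with $C_1$ independent of $M$.

\smallskip
\textbf{Step 3. Closing the bootstrap.} Write $r=e+(z-y)+(\ya-\delta w)$. By Lemma \ref{yeq}, \eqref{near}, \eqref{zb} and \eqref{Xi},
\[
\|\Delta\|_{L^2}\le\|e\|_{L^2_\flat}+O_M(\ve\eta)\le C_1\eta+O_M(\ve\eta).
\]
Take $M=4C_1$, and then $\ve$ small. Both bootstrap bounds improve by a factor of two. Moreover $\|z\|+|\bt-\bt_0|\lesssim\ve$, so the solution stays well inside the coordinate neighborhood. The ansatz at time $t$ depends only on earlier times, and the construction of Section \ref{S6} works equally with $2M$ in place of $M$. Thus all these quantities are continuous in $T_*$, and we may take $T_*=T$. From now on $M$ and $\ve$ are fixed.

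\smallskip
\textbf{Step 4. Identification of $F$.} By conservation of energy and \eqref{energy},
\[
16\bt(t)+E[z(t)]=16\bt(0)+O(\delta).
\]
On the other hand $E[z]=\|\ya\|^2+O(\eta)$, since $\|\cdot\|$ is the norm on the half-line. In $\|\ya\|^2$, the oscillatory products contribute $O(\delta^2)$, by \eqref{sep} and one integration by parts in $x$. At fixed $t$ we have $|dx|=\hat v_k\hat J_k\,|d\hat s_k|$. Hence, by \eqref{Gamma2},
\begin{equation}\label{Ez}
E[z(t)]=\sum_k\int_0^\infty\hat\Omega_k^2|A_k|^2\,dx+O(\eta)=\delta^2\int_0^t\Gamma(\hat\bt(s))\,ds+O(\eta).
\end{equation}
Together with \eqref{betahat}, this gives $\delta^2\int_0^t(16F+\Gamma)(\hat\bt(s))\,ds=O(\eta)$. Let $\delta\to0$ with $\tau=\delta^2t$ fixed, then divide by $\tau$ and let $\tau\to0$. We obtain $16F(\bt_0)=-\Gamma(\bt_0)$. As $\bt_0$ is an arbitrary nonresonant value, $F=-\Gamma/16$ on the whole nonresonant set.

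\smallskip
\textbf{Step 5. Conclusion.} Since $\hat\bt(0)=\bt_0+O(\eta)$, we now have $\bt(t)=\bar\bt(\delta^2t)+O(\eta)$. By quasi-locality, $\|\vec\phi-\vec U(\theta,\bt)\|_*\lesssim\|z\|_*\lesssim\eta$, which proves \eqref{main1}. The coordinates are bi-Lipschitz, so
\[
\|z\|\lesssim d(t)\lesssim\|z\|+|\bt-\bt_0| .
\]
The upper bound in \eqref{main2} follows from \eqref{zb}. The lower bound follows from \eqref{Ez}, because $\Gamma(\hat\bt)\ge\Gamma(\bt_0)/2$ if $\ve$ is small. \qed

\appendix
\section{Proof of Theorem \ref{DSG}}\label{App}

We may take $g=\sin2\phi-2\sin\phi$. We use Hirota's formula \cite{Hi}. Let $e_j=\rho_je^{p_jx+q_jt}$ with $p_j^2-q_j^2=1$, and
\[
a_{ij}=\frac{1-p_ip_j+q_iq_j}{1+p_ip_j-q_iq_j},\qquad e_I=\prod_{j\in I}e_j\prod_{i<j\in I}a_{ij}.
\]
Then $4\arctan\big(\sum_{|I|\text{ odd}}e_I\big/\sum_{|I|\text{ even}}e_I\big)$ solves SG. Add to $U$ one more exponential $\rho e^{i\mu x-ik\theta}$, with $\mu=\sqrt{k^2\om^2-1}$, and differentiate at $\rho=0$. This gives a solution $f$ of \eqref{lin}, which we normalize so that $|f|\to1$ as $x\to\pm\infty$. Up to a unimodular constant, its even part (for $B$) or odd part (for $W$) is $f_k$. By the parity of $g(U)$, we may compute $|m_k|$ with $f$ in place of $f_k$.

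\subsection{Breathers}
As in \cite{D2}, we look at large $k$. Here
\[
f=e^{i\mu x-ik\theta}\bigg[1-\frac{2\bt\om^2\big(\bt(\cosh^2\bt x-\sin^2\theta)-i\mu\cosh\bt x\sinh\bt x+ik\bt\sin\theta\cos\theta\big)}{(\mu^2+\bt^2)(\om^2\cosh^2\bt x+\bt^2\sin^2\theta)}\bigg].
\]
The shift $x\mapsto x+i\pi/\bt$ multiplies $g(B)f$ by $-e^{-\pi\mu/\bt}$. So $\int_\R g(B)f\,dx$ is a nonzero multiple of the sum of the residues in $0<\operatorname{Im}x<\pi/\bt$. Put $x=i\pi/(2\bt)+y$ and $p_\pm=\om\sinh\bt y\pm\bt\sin\theta$. Then $e^{iB}=(p_+/p_-)^2$, and the bracket in $f$ becomes
\[
\mathcal B=1+\frac{2\bt\om^2\big(i\mu\sinh\bt y\cosh\bt y+ik\bt\sin\theta\cos\theta-\bt(\sinh^2\bt y+\sin^2\theta)\big)}{(\mu^2+\bt^2)\,p_+p_-}.
\]
Let $k$ be odd. The substitution $\theta\mapsto\theta+\pi$ shows that the terms $e^{-ijB}$ of $g(B)$ contribute as much as the terms $e^{ijB}$. Thus $m_k$ is a nonzero multiple of
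\[
I_k=\int_{-\pi}^{\pi}\operatorname*{Res}_{y=y(\theta)}\Big[\big((p_+/p_-)^4-2(p_+/p_-)^2\big)\mathcal B\,e^{i\mu y-ik\theta}\Big]d\theta,
\]
where $y(\theta)$ is the real zero of $p_-$. Since $\mu=k\om+O(1/k)$, the phase is $k(\om y(\theta)-\theta)+O(1/k)$. Its only critical point is $\theta=0$, where $\om y(\theta)-\theta=-\theta^3/(6\om^2)+O(\theta^5)$.

Let $h=y-y(\theta)$, and let $O_j$ denote analytic functions vanishing to order $j$ at $(h,\theta)=0$, uniformly in $k$. Then
\[
(p_+/p_-)^4\mathcal B=\frac{(h+2\theta/\om)^4+O_5}{h^4}+\frac{2i}{k\om}\,\frac{(h+2\theta/\om)^4+O_5}{h^5}+\frac{O_4}{k^2h^5}.
\]
A monomial $h^i\theta^j$ in the first two numerators contributes $O(k^{3-i-(j+1)/3})$ to $I_k$, by stationary phase. The largest contribution comes from $i=0$, $j=4$. The last fraction and the term $(p_+/p_-)^2$ give $O(k^{1/3})$. Hence
\[
I_k=\Big(\frac16-\frac1{12}\Big)(ik\om)^3\int_\R\Big(\frac{2\theta}\om\Big)^4e^{-ik\theta^3/(6\om^2)}\,d\theta+O(k).
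\]
The oscillatory integral is a nonzero multiple of $k^{-5/3}$, because $\mathrm{Ai}^{(4)}(0)=2\mathrm{Ai}'(0)\ne0$. So $|I_k|$ is comparable to $k^{4/3}$, and $m_k\ne0$ for all large odd $k$.

\subsection{Wobbling kinks}
We take $k=2$, which radiates for $\bt<\sqrt3/2$. The wobbling kink corresponds to
\[
e_1=\frac{1+\bt}{1-\bt}\,e^x,\qquad e_{2,3}=-\frac\bt{1-\bt}\,e^{\bt x\pm i\theta}.
\]
Write $\mathsf T=\tanh x$, $\mathsf S=\sech x$ and $X_\pm=\frac12\bt e^{\pm i\theta}\sech\bt x$. Divide Hirota's sums by $(1+e^{2x})^{1/2}(1+e^{2\bt x})$. This shows that
\[
g(W)f=e^{i\mu x-2i\theta}\,H(\bt,\mathsf T,\mathsf S,\tanh\bt x,X_+,X_-),
\]
where $H$ is analytic for small $(\bt,X_+,X_-)$ and $H=O((\mathsf S+|X_+|+|X_-|)^3)$. The $\theta$-average keeps only the monomials $X_+^{j+2}X_-^j$. Those with $j\geq1$ contribute $O(\bt^3)$ to $m_2$. The coefficient of $X_+^2$ is $O(\mathsf S)$, so by dominated convergence we may evaluate it at $\bt=\tanh\bt x=X_-=0$.

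At this point $\mu=\sqrt3$. With $X=X_+$ and $\mathsf N=1-2\mathsf SX+X^2$, Hirota's formula gives
\begin{gather*}
\cos\frac W2=-\frac{\mathsf T(1-X^2)}{\mathsf N},\qquad\sin\frac W2=\frac{\mathsf S-2X+\mathsf SX^2}{\mathsf N},\\
f=e^{i\mu x-2i\theta}\,\frac{(i\mu-\mathsf T)(1+3X^2)-4i\mu\mathsf SX}{(1+i\mu)\mathsf N}.
\end{gather*}
As $g(W)=-8\sin^3\frac W2\cos\frac W2$, the coefficient of $X^2$ in $H$ is
\[
\frac8{1+i\mu}\Big(i\mu\mathsf T\big(12\mathsf S-36\mathsf S^3+20\mathsf S^5\big)-\mathsf T^2\big(12\mathsf S-60\mathsf S^3+60\mathsf S^5\big)\Big).
\]
Let $\mathcal I_j=\int\mathsf S^je^{i\mu x}dx$. Then $\mathcal I_1=\pi\sech(\sqrt3\pi/2)$, and integration by parts gives
\[
\int\mathsf T\mathsf S^je^{i\mu x}dx=\frac{i\mu}j\,\mathcal I_j,\qquad\mathcal I_3=\mathcal I_5=2\mathcal I_1,\qquad\mathcal I_7=\frac{28}{15}\mathcal I_1 .
\]
The two terms in the parenthesis therefore contribute $12\mathcal I_1$ and $4\mathcal I_1$, and
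\[
|m_2|=16\pi\sech\Big(\frac{\sqrt3\pi}2\Big)\bt^2+o(\bt^2)\qquad(\bt\to0).
\]
The same factor $\pi\sech(\sqrt3\pi/2)$ appears in the Fermi golden rule for the internal mode computed in \cite{CLY}. Thus $\Gamma>0$ for small $\bt$. Finally, $|m_2|^2$ is real analytic on $(0,\sqrt3/2)$, so its zeros there are isolated. \qed

\end{document}
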